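# The number of generators of a prime ideal in a given degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caviglia and De Stefani proved that a homogeneous prime ideal of height $h$ has at most $h^{2^{j+1}-3}$ minimal generators of degree $j$. We prove the bound $(9h)^{3^{j/2}}$, over any field and for every homogeneous ideal whose associated primes have height at most $h$. We show that the largest possible numbers of cubic and quartic generators of a prime have order exactly $h^4$ and $h^6$. We also show that doubly exponential growth in $j$ is unavoidable, even for primes of height two.

## 1. Introduction

Let $S=K[x_1,\dots,x_n]$ be a standard graded polynomial ring over a field $K$, with homogeneous maximal ideal $\mathfrak m$. For a homogeneous ideal $I$ put $\beta_{i,j}(I)=\dim_K\operatorname{Tor}_i^S(I,K)_j$, so that $\beta_{0,j}(I)$ counts the minimal generators of degree $j$. Let $B(h,j)$ be the supremum of $\beta_{0,j}(P)$ over all $n$ and all homogeneous primes $P$ of height at most $h$. Requiring height exactly $h$ gives the same number, since one can add new variables to $P$.

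### Previous results

Over an algebraically closed field, Castelnuovo's classical bound gives $B(h,2)=\binom{h+1}2$. Caviglia and De Stefani [CD1] proved, over any field, that
$$\beta_{0,j}(I)\le h^{2^{j+1}-3}\tag{1}$$
for every unmixed radical ideal $I$ of height $h$. In [CD2] they obtained sharp bounds for the quadratic strand of such ideals, including $\beta_{0,2}(I)\le h^2$, and remarked that their method becomes intractable for higher strands. To my knowledge, (1) is the best previous general bound for $j\ge3$, and it was not known whether its doubly exponential shape is necessary.

### New results

For $s\ge1$ put
$$e_{2s}=2\cdot3^{s-1},\qquad e_{2s+1}=4\cdot3^{s-1}.$$
Note that $e_j<3^{j/2}$. All results below hold over every field.

**Theorem A.** *Let $I\subsetneq S$ be a homogeneous ideal whose associated primes all have height at most $h$, where $h\ge1$. For every $j\ge2$,*
$$\beta_{0,j}(I)\le(9h)^{e_j}.$$
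*More generally, $\beta_{i,i+j}(I)\le p^2\binom pi$ for all $i\geq 0$, where $p=(9h)^{e_j/2}$. If $h\ge2$, then also*
$$\beta_{0,j}(I)\le2\left(h+\tfrac12\right)^{2^{j-1}}.\tag{2}$$

Thus the growth rate of the exponent drops from $2^j$ to $(\sqrt3)^j$, and $I$ need be neither radical nor unmixed. The supplementary bound (2) is at most $h^{2^j+1}$, so Theorem A strictly improves (1) for every $h\ge2$ and $j\ge3$. For quadrics in unmixed radical ideals, [CD2] remains sharper.

**Theorem B.** *Let $j\ge3$ and suppose $g=\lfloor h/(j+1)\rfloor\ge6$. Then*
$$B(h,j)\ge\binom g2g^{2j-4}.$$
*Consequently $B(h,3)=\Theta(h^4)$ and $B(h,4)=\Theta(h^6)$ as $h\to\infty$.*

The exponents of $h$ compare as follows.

| $j$ | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|
| upper bound (1) | 13 | 29 | 61 | 125 | 253 | 509 |
| upper bound, Theorem A | **4** | **6** | 12 | 18 | 36 | 54 |
| lower bound, Theorem B | **4** | **6** | 8 | 10 | 12 | 14 |

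**Theorem C.** *Let $t\ge1$ and $b\ge2$ be integers.*

1. *If $h\ge b(t+1)$ and $j\ge2t+2$, then $B(h,j)\ge b^{(3/2)^t}$.*
2. *If $j\ge8t+4$, then $B(2,j)\ge2^{(3/2)^t}$.*

*Consequently there is an absolute constant $j_0$ such that, for all $h\ge2$ and $j\ge j_0$,*
$$h^{1.05^{\,j}}\le B(h,j)\le(9h)^{3^{j/2}}.$$

We do not determine the optimal exponent of $h$ for $j\ge5$. By Theorems A and C, its exponential growth rate in $j$ lies between $\sqrt{3/2}$ and $\sqrt3$.

The main new tool is Proposition 2.1, which uses secant varieties to lift linear syzygies from a general linear subspace. Several other ingredients have precedents. The linkage step in §3 extends the one in [CD1]. The Koszul homology estimate in Lemma 3.3 is of the kind used in [CHH]. Packing many forms into the coefficients of one form is an idea from [M] and [B+], and Rees algebras were used as a source of badly behaved primes in [C+].

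## 2. Lifting linear syzygies

In this section $K$ is algebraically closed, of any characteristic. Let $E$ be a finite-dimensional vector space, let $A=\operatorname{Sym}(E^*)$, and let $F$ be a graded free $A$-module. Let $V\subseteq F_d$ be a subspace of dimension at most $r$, where $r\ge1$.

For a subspace $L\subseteq E$, write $F|_L=F/L^\perp F$ and put
$$Z(L)=\ker(L^*\otimes V\to F|_L),\qquad z(L)=\dim\operatorname{coker}\big(Z(E)\to Z(L)\big).$$
So $z(L)$ counts the linear syzygies of $V$ on $L$ that do not lift to $E$.

**Proposition 2.1.** *There are integers $y_1,y_2,\ldots\ge0$ with $\sum_k y_k\le r$ and the following property. If $k\ge1$ and $2r(k+1)\le l\le\dim E$, then a general subspace $L$ of dimension $l$ satisfies*
$$z(L)\le r(y_k+1).$$

We write $\langle X\rangle$ for the linear span of $X$. For a closed cone $X$, we write $X_t$ for the closure of the $t$-fold sum $X+\dots+X$. We use three standard facts.

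- A general subspace of dimension $l$ meets a $K^*$-stable constructible set of codimension $c<l$ in dimension $l-c$.
- A linear map whose kernel meets a closed cone only in $0$ is finite on that cone.
- If a constructible subset of a product of two irreducible varieties has dense general fibres over one factor, then it does so over the other. We call this *exchanging quantifiers*. The sets to which we apply it are constructible by Chevalley's theorem.

We also need a version of the classical nondegeneracy of general linear sections.

**Lemma 2.2.** *Let $X\subseteq E$ be a nonempty $K^*$-stable constructible set, and suppose that every component of $\overline X$ has codimension at most $r$. If $L$ is general of dimension $l\ge2r+1$, then $\langle X\cap L\rangle=\langle X\rangle\cap L$.*

*Proof.* Replacing $X$ by a dense subset, we may assume that it is smooth, locally closed and does not contain $0$. For $p_0\in X$, the tangent space $T_{p_0}X$ is a subspace of $\langle X\rangle$ that contains $p_0$ and has codimension at most $r$ in $E$. Hence there are $p_1,\dots,p_t\in X$, with $t\le r$, such that $p_0,\dots,p_t$ are independent and
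$$T_{p_0}X+\langle p_1,\dots,p_t\rangle=\langle X\rangle.\tag{3}$$

Let $X^{(i)}$ be the component containing $p_i$. Consider all tuples $(p_0,\dots,p_t,L)$ of independent points $p_i\in X^{(i)}$ together with an $l$-dimensional subspace $L$ containing them. They form an irreducible variety. It dominates the Grassmannian, because a general $L$ meets each $X^{(i)}$ in dimension at least $l-r\geq t+1$.

On this variety, (3) and the equality $T_{p_0}X+L=E$ are nonempty open conditions. So a general $L$ contains points satisfying both. By transversality, $X\cap L$ is smooth at $p_0$ with tangent space $T_{p_0}X\cap L$. Therefore
$$\langle X\cap L\rangle\supseteq(T_{p_0}X\cap L)+\langle p_1,\dots,p_t\rangle=\langle X\rangle\cap L.\qquad\square$$

*Proof of Proposition 2.1.* We may assume that $F$ has finite rank $b$. Each $f\in V$ is then a tuple of forms $f^{(1)},\dots,f^{(b)}$ of fixed degrees. Put $\Xi=K^b$ and define
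$$\operatorname{ev}:E\times\Xi\to V^*,\qquad\operatorname{ev}(x,\xi)(f)=\sum_i\xi_if^{(i)}(x).$$
A rescaling of $x$ can be compensated by rescaling the coordinates of $\xi$.

The closure $Y$ of the image of $\operatorname{ev}$ is an irreducible cone spanning $V^*$. Set
$$y_k=\dim Y_{k+1}-\dim Y_k.$$
Then $y_k\ge0$ and $\sum y_k\le r$.

Identify $L^*\otimes V$ with $\operatorname{Hom}(V^*,L^*)$. Then $\sigma\in Z(L)$ if and only if
$$\sigma(\operatorname{ev}(x,\xi))(x)=0\quad\text{for all }(x,\xi)\in L\times\Xi.\tag{4}$$

For $\phi$ in the image of $\operatorname{ev}$, let $X_\phi\subseteq E$ be the projection of $\operatorname{ev}^{-1}(\phi)$. This set is $K^*$-stable. Since the fibre is cut out by at most $r$ equations, every component of $\overline{X_\phi}$ has codimension at most $r$. In particular $X_\phi^\perp\subseteq E^*$ has dimension at most $r$. Hence
$$U=\overline{\textstyle\bigcup_\phi X_\phi^\perp}\subseteq E^*$$
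is a closed cone of dimension at most $2r$.

**Step 1: genericity.** A general $L$ of dimension $l\ge2r(k+1)$ has the following properties.

- **(G1)** $L^\perp\cap U_{k+1}=0$.
- **(G2)** For general $\phi\in Y$, every linear form on $L$ vanishing on $X_\phi\cap L$ extends to an element of $X_\phi^\perp$.
- **(G3)** $L$ contains a subspace $W$ of dimension $y_k+1$ such that $Y_k+Y_W$ is dense in $Y_{k+1}$, where $Y_W=\operatorname{ev}(W\times\Xi)$.

Property (G1) holds because $\dim U_{k+1}\le2r(k+1)\le\operatorname{codim}L^\perp$. Property (G2) follows from Lemma 2.2 by exchanging quantifiers.

For (G3), consider the dominant map
$$Y_k\times E\times\Xi\to Y_{k+1},\qquad(\phi,x,\xi)\mapsto\phi+\operatorname{ev}(x,\xi).$$
Its fibre over a general $\psi$ embeds in $E\times\Xi$ with codimension $y_k$. The projection of this fibre to $E$ is $K^*$-stable and has codimension at most $y_k$, so it meets a general $W$ of dimension $y_k+1$. For such $W$ we have $\psi\in Y_k+Y_W$. Exchanging quantifiers shows that $Y_k+Y_W$ is dense for general $W$, and a general $L$ contains a general $W$.

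**Step 2: a large subspace of syzygies.** Let $Z_0$ be the kernel of the restriction map $Z(L)\to W^*\otimes V$. Its codimension in $Z(L)$ is at most $r(y_k+1)$. It suffices to show that every $\sigma\in Z_0$ lifts to $Z(E)$.

Write $\sigma=\sum\ell_i\otimes f_i$ with $\ell_i|_W=0$. For $x\in W$, $v\in L$ and an indeterminate $\tau$,
$$0=\sum\ell_i(x+\tau v)f_i(x+\tau v)=\tau\sum\ell_i(v)f_i(x+\tau v).$$
Dividing by $\tau$ and setting $\tau=0$ gives $\sum\ell_i(v)f_i(x)=0$. That is,
$$\sigma(Y_W)=0.\tag{5}$$

**Step 3: a pointwise lift.** Consider the closed cone
$$\Gamma=\{(\phi,u)\in Y\times U:\ u|_L=\sigma(\phi)\}.$$
For $t\le k+1$, every point $(\phi,u)$ of $\Gamma_t$ lies in $Y_t\times U_t$ and satisfies $u|_L=\sigma(\phi)$. By (G1), $\Gamma_t$ meets $0\times E^*$ only in $0$. Hence $\Gamma_t\to Y_t$ is finite.

The map $\Gamma\to Y$ is injective, since $L^\perp\cap U_2=0$. By (4) and (G2), for general $\phi\in Y$ there is a point
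$$(\phi,u)\in\Gamma\quad\text{with }u\in X_\phi^\perp.\tag{6}$$
So $\Gamma\to Y$ is finite, injective and dominant, and is therefore a homeomorphism. In particular $\Gamma$ and all the $\Gamma_t$ are irreducible.

**Step 4: the lift is linear.** By (5), $Y_W\times0\subseteq\Gamma$. Thus $\Gamma_k+(Y_W\times0)$ is contained in $\Gamma_{k+1}$, and by (G3) its image in $Y_{k+1}$ is dense. Since $\Gamma_{k+1}$ is irreducible and finite over $Y_{k+1}$, this subset is dense in $\Gamma_{k+1}$. Therefore
$$\Delta=\overline{\Gamma_k+(\langle Y_W\rangle\times0)}$$
contains $\Gamma_{k+1}$. As $\Delta$ is stable under translation by $\langle Y_W\rangle\times0$, it follows that $\Gamma+\Delta\subseteq\Delta$. Since $0\in\Delta$ and $\Gamma$ is a cone,
$$\langle\Gamma\rangle\subseteq\Delta\subseteq V^*\times U_k.$$

Every point of $\langle\Gamma\rangle$ satisfies $u|_L=\sigma(\phi)$, so (G1) gives $\langle\Gamma\rangle\cap(0\times E^*)=0$. Also $\langle\Gamma\rangle$ surjects onto $\langle Y\rangle=V^*$. Hence $\langle\Gamma\rangle$ is the graph of a linear map $\tilde\sigma:V^*\to E^*$ lifting $\sigma$.

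By (6), $\tilde\sigma(\operatorname{ev}(x,\xi))(x)=0$ for general $(x,\xi)\in E\times\Xi$, and therefore for all $(x,\xi)$. So $\tilde\sigma\in Z(E)$. $\square$

## 3. Proof of Theorem A

Extending the field and adjoining variables preserve Betti numbers and the heights of associated primes. So we assume that $K$ is algebraically closed and that $n$ exceeds all the indices used below, which are bounded in terms of $h$ and $j$. We also assume $I\ne0$.

### 3.1. Setup

Let $Q$ be a homogeneous primary component of $I$, and choose a homogeneous complete intersection $\mathfrak f\subseteq Q$ of the same height. Gorenstein duality at the prime $\sqrt Q$ gives $Q=\mathfrak f:(\mathfrak f:Q)$. Multiplication by homogeneous generators of $\mathfrak f:Q$ therefore embeds $S/Q$ in a finite sum of shifts of $S/\mathfrak f$.

Summing over the primary components gives a graded embedding
$$R=S/I\subseteq N,$$
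where $N$ is finitely generated and $\operatorname{depth}N\ge n-h$. Choose coordinates so that $x_{h+1},\dots,x_n$ is an $N$-regular sequence. Then $N$ is a graded free module over $K[x_{h+1},\dots,x_n]$. All later coordinate changes take place within this subring.

Put $\mathfrak a_m=(x_{m+1},\dots,x_n)$. For $h\le m\le n$ define
$$D_m=\ker(R/\mathfrak a_mR\to N/\mathfrak a_mN),\qquad\delta_m(d)=\dim(D_m)_d,$$
and, for $d\ge0$,
$$c_m(d)=\binom{h+d-1}d+\sum_{h<u\le m}\delta_u(d-1).$$
A linear change of $x_{m+1},\dots,x_n$ does not affect $\delta_u$ or $c_u$ for $u\le m$.

**Lemma 3.1.** *We have $\delta_m(d)\le c_m(d)$ and $c_m(d+1)\le m\,c_m(d)$.*

*Proof.* Let $m>h$. An element of the kernel of $D_m\to D_{m-1}$ has the form $x_mf$ with $f\in R/\mathfrak a_mR$. Since $x_m$ is regular on $N/\mathfrak a_mN$, we have $f\in D_m$. Hence
$$\delta_m(d)\le\delta_{m-1}(d)+\delta_m(d-1).$$
Together with $\delta_h(d)\le\dim K[x_1,\dots,x_h]_d$, this proves the first inequality. The second follows from $\binom{h+d}{d+1}\le h\binom{h+d-1}d\le h\,c_m(d)$ and from $\delta_u(d)\le c_m(d)$ for $u\le m$. $\square$

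**Lemma 3.2.** *Suppose that $\delta_m(e)=0$ for all $e<d$ and that $\delta_m(d)\le r$, where $r\ge1$. Then:*

(a) *$\delta_{m+l}(e)=0$ for all $e<d$ and $l\ge0$.*

*After a general linear change of $x_{m+1},\dots,x_n$, the following also hold.*

(b) *$\delta_{m+l}(d)\le\max(r-l,0)$ for all $l\ge0$.*

(c) *There are integers $y_k\ge0$ with $\sum_{k\ge1}y_k\le r$ such that, whenever $k\ge1$ and $l\ge2r(k+1)$,*
$$\delta_{m+l}(d+1)\le\delta_m(d+1)+r(y_k+1).$$

*Proof.* Let $A=K[x_{m+1},\dots,x_n]$. Choose a homogeneous basis of a complement of $D_m$ in $R/\mathfrak a_mR$, and lift it to $R$. The lifts are independent in $N/\mathfrak a_mN$, so they are part of a homogeneous $A$-basis of $N$. If $G$ is their $A$-span, then
$$N=G\oplus F,\qquad R=G\oplus M,\qquad M=R\cap F,$$
with $F$ graded free. Moreover,
$$M/\mathfrak a_mM\cong D_m,\qquad D_{m+l}\cong(M\cap\mathfrak a_{m+l}F)/\mathfrak a_{m+l}M,$$
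where the $\mathfrak a$'s are now viewed as ideals of $A$.

The first isomorphism shows that $M$ vanishes in degrees below $d$, which proves (a). It also shows that $V=M_d$ has dimension at most $r$, and that $A_1V$ has codimension $\delta_m(d+1)$ in $M_{d+1}$.

Let $E=(A_1)^*$, and let $L\subseteq E$ be the zero set of $\mathfrak a_{m+l}$. After a general coordinate change, $L$ is a general subspace of dimension $l$.

The space $(D_{m+l})_d$ is the kernel of $V\to F|_L$. Vanishing at a general point imposes a nontrivial condition on any nonzero subspace of $V$. Applying this to $l$ general points in succession proves (b).

Finally,
$$\delta_{m+l}(d+1)\le\delta_m(d+1)+\dim\frac{A_1V\cap L^\perp F}{L^\perp V}.$$
Lift an element of $Z(L)$ arbitrarily to $A_1\otimes V$ and multiply out. This identifies the last quotient with $\operatorname{coker}(Z(E)\to Z(L))$. Now (c) follows from Proposition 2.1. $\square$

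### 3.2. Adapted coordinates

Call the coordinates *$(d,m,r)$-adapted* if
$$\delta_m(e)=0\ \text{ for all }e<d,\qquad c_m(d)\le r.$$
By Lemma 3.2(a), we then have $c_{m'}(d)=c_m(d)$ for all $m'\ge m$. So the coordinates remain adapted when $m$ or $r$ is increased. The initial coordinates are $(0,h,1)$-adapted.

**Lemma 3.3.** *If $(j,m,r)$-adapted coordinates exist and $j\geq1$, then $\beta_{i,i+j}(I)\le r\binom{m-1}i$.*

*Proof.* Put $\alpha_u=\dim(0:_{R/\mathfrak a_uR}x_u)_{j-1}$. For $u>h$ this annihilator lies in $D_u$, so $\alpha_u\le\delta_u(j-1)$. In particular $\alpha_u=0$ for $u>m$. For $u\le h$ we have $\alpha_u\le\binom{u+j-2}{j-1}$. Summing gives $\sum_u\alpha_u\le c_m(j)\le r$.

Let $b_i(u)=\dim H_{i+1}(x_{u+1},\dots,x_n;R)_{i+j}$, where $H$ denotes Koszul homology. The long exact sequence of Koszul homology gives
$$b_0(u-1)\le b_0(u)+\alpha_u,\qquad b_i(u-1)\le b_i(u)+b_{i-1}(u)\quad(i\ge1).$$
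Since $b_i(n)=0$, descending induction gives $b_i(v)\le\sum_{u>v}\binom{u-v-1}i\alpha_u$. The lemma follows because $b_i(0)=\beta_{i,i+j}(I)$. $\square$

**Lemma 3.4 (one step).** *If $(d,m,r)$-adapted coordinates exist, then so do $\big(d+1,\ m+r,\ mr+\binom r2\big)$-adapted coordinates.*

*Proof.* Apply Lemma 3.2. Then $\delta_{m+r}(e)=0$ for $e\le d$, and by Lemma 3.1,
$$c_{m+r}(d+1)\le c_m(d+1)+\sum_{l=1}^r(r-l)\le mr+\binom r2.\qquad\square$$

Two applications of Lemma 3.4 raise $r$ to roughly its fourth power. Proposition 2.1 lets us replace the fourth power by a cube.

**Lemma 3.5 (two steps).** *If $(d,q,q^2)$-adapted coordinates exist, then so do $\big(d+2,\ 9q^3,\ (9q^3)^2\big)$-adapted coordinates.*

*Proof.* Lemma 3.1 gives $\delta_q(d+1)\le c_q(d+1)\le q^3$ and $c_q(d+2)\le q^4$. Apply Lemma 3.2 with $m=q$ and $r=q^2$. By (b), for every $l\geq0$,
$$\delta_{q+l}(d+1)\le c_{q+l}(d+1)\le q^3+\binom{q^2}2\le2q^3+q^4.\tag{7}$$
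By (c), if $k\ge1$ and $2q^2(k+1)\le l<2q^2(k+2)$, then
$$\delta_{q+l}(d+1)\le2q^3+q^2y_k.\tag{8}$$

Since $\sum y_k\le q^2$, there is $k_0\in\{1,\dots,q\}$ with $y_{k_0}\le q$. Put $l_0=2q^2(k_0+1)\le4q^3$ and $m'=q+l_0$. Using (7) for $l<4q^2$ and (8) for the remaining $l\le l_0$, we get
$$c_{m'}(d+2)\le q^4+2q^3l_0+4q^2\cdot q^4+2q^2\cdot q^2\sum_ky_k\le15q^6.$$

Since $l_0\ge q^2$, we have $\delta_{m'}(e)=0$ for $e\le d$. By (8), $\delta_{m'}(d+1)\le3q^3$. Apply Lemma 3.2 again, now with $(m',d+1,3q^3)$ in place of $(m,d,r)$. For $m''=m'+3q^3\le8q^3$ we obtain $\delta_{m''}(e)=0$ for $e\le d+1$, and
$$c_{m''}(d+2)\le15q^6+\binom{3q^3}2\le20q^6.\qquad\square$$

### 3.3. Conclusion of the proof

Two applications of Lemma 3.4 take $(0,h,1)$ to $(1,h+1,h)$ and then to $\big(2,2h+1,h(h+1)+\binom h2\big)$. In particular, $(2,3h,(3h)^2)$-adapted coordinates exist.

Put $q_1=3h$ and $q_{s+1}=9q_s^3$, so that $3q_s=(9h)^{3^{s-1}}$. By Lemma 3.5, $(2s,q_s,q_s^2)$-adapted coordinates exist. By Lemma 3.4, so do $\big(2s+1,(3q_s)^2,(3q_s)^4\big)$-adapted coordinates. For either parity of $j$ we obtain $(j,p,p^2)$-adapted coordinates with $p=(9h)^{e_j/2}$. Lemma 3.3 gives $\beta_{i,i+j}(I)\le p^2\binom pi$.

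For (2), use Lemma 3.4 alone. It gives $(d,m_d,r_d)$-adapted coordinates, where $m_0=h$, $r_0=1$ and
$$m_{d+1}=m_d+r_d,\qquad r_{d+1}=m_dr_d+\binom{r_d}2=\binom{m_{d+1}}2-\binom{m_d}2.$$
Thus $2m_{d+1}=m_d^2+m_d-m_{d-1}(m_{d-1}-1)$ for $d\ge1$. If $m_d\le m_{d-1}(m_{d-1}-1)$, it follows that
$$m_{d+1}\le m_d^2/2\le m_d(m_d-1).$$
For $h\ge2$ the hypothesis holds at $d=2$, since $m_1=h+1$ and $m_2=2h+1$. Hence it holds for all $d\ge2$, and
$$\beta_{0,j}(I)\le r_j\le m_{j+1}\le2(m_2/2)^{2^{j-1}}.$$
This completes the proof of Theorem A. $\square$

## 4. Proof of Theorem B

From now on $K$ is arbitrary. Put $e=j-2$ and $p=g^e$. Define sets of integers
$$C_1=\{1,\dots,g\}+\{0,\ p+1,\ 2p+2\},\qquad C_s=g^{s-1}\{0,\dots,g-1\}\quad(2\le s\le e).$$
By base-$g$ expansion, $C=C_1+\dots+C_e$ consists of the integers in $[0,3p+3]$ that are not divisible by $p+1$. If one summand $C_s$ is omitted, the resulting sumset has at most $3g^{e-1}\le p/2$ elements.

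Let $S$ have variables $y_{s,u}$ (for $1\le s\le e$, $u\in C_s$) and $z_{a,i}$ (for $1\le a\le g$, $0\le i\le p$). Let $T=K[\lambda_1,\dots,\lambda_e,t,z_{a,i}]$, and define
$$\theta:S\to T,\qquad y_{s,u}\mapsto\lambda_st^u,\quad z_{a,i}\mapsto z_{a,i}.$$
Put
$$G_a=\sum_{i=0}^pz_{a,i}t^i,\qquad\mathfrak g=(G_1,\dots,G_g),\qquad P=\theta^{-1}(\mathfrak g).$$

Eliminating the $z_{a,0}$ shows that $T/\mathfrak g$ is a polynomial ring, so $P$ is prime. Since $1,2\in C_1$, the rings $S/P$ and $T/\mathfrak g$ have the same fraction field. There are $(e+2)g$ variables $y_{s,u}$, so
$$\operatorname{ht}P=(e+2)g-(e+1)+g\le(j+1)g\le h.$$

Grade $S$ by the degree in each block $y_{s,*}$ and in each block $z_{a,*}$, and grade $T$ correspondingly, with $t$ of degree zero. There is also a *weight* grading, in which $t,\lambda_s,y_{s,u},z_{a,i}$ have weights $1,0,u,-i$. Both $\theta$ and $\mathfrak g$ respect all these gradings. In particular $P$ is homogeneous in the standard grading.

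Fix $a<b$. Let $\mathbf d$ be the block degree that is $1$ in every $y$-block and in the blocks $z_{a,*}$ and $z_{b,*}$, and $0$ elsewhere. Its total degree is $j$. We will show that
$$\theta\big((\mathfrak mP)_{\mathbf d}\big)=0,\qquad\dim\theta(P_{\mathbf d})\ge p^2.\tag{9}$$
Then $\dim(P/\mathfrak mP)_{\mathbf d}\ge p^2$, and summing over the pairs $a<b$ gives $\beta_{0,j}(P)\ge\binom g2g^{2j-4}$.

Note that $\theta(P)=\mathfrak g\cap\theta(S)$ and that $\theta(S)$ is spanned by monomials. Consider a multihomogeneous element of $\mathfrak g$ of weight $w$ that is bilinear in $z_{a,*},z_{b,*}$ and involves no other $z$-block. It is a monomial in the $\lambda_s$ times
$$\Phi=\Big(\sum_i\mu_iz_{a,i}t^{w+i}\Big)G_b+\Big(\sum_k\nu_kz_{b,k}t^{w+k}\Big)G_a=\sum_{i,k=0}^p(\mu_i+\nu_k)z_{a,i}z_{b,k}t^{w+i+k},$$
for some scalars $\mu_i,\nu_k$.

*First assertion of (9).* We show that $\theta(P)$ vanishes in each degree obtained from $\mathbf d$ by omitting one block.

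Omit $z_{b,*}$; the case of $z_{a,*}$ is symmetric. An element of $\mathfrak g$ of the resulting degree and of weight $w$ is a scalar multiple of $\lambda_1\cdots\lambda_et^wG_a$. A nonzero such element lies in $\theta(S)$ only if $w,\dots,w+p$ all belong to $C$. This is impossible, because one of them is divisible by $p+1$.

Now omit a $y$-block, and let $C'$ be the sum of the remaining sets $C_s$. Membership in $\theta(S)$ forces $\mu_i+\nu_k=0$ whenever $w+i+k\notin C'$. Since $2|C'|<p+1$, for any $i,i'$ there is a $k$ such that neither $w+i+k$ nor $w+i'+k$ lies in $C'$. Hence all the $\mu_i$ are equal. Likewise all the $\nu_k$ are equal, and the two common values add up to zero. So $\Phi=0$.

*Second assertion of (9).* Fix $0\le w<p$ and choose $\mu_0,\dots,\mu_p$ arbitrarily. For each $k$, put $\nu_k=-\mu_i$, where $i$ is the unique index such that $p+1$ divides $w+i+k$. Every exponent of $t$ occurring in $\Phi$ then lies in $C$, so $\lambda_1\cdots\lambda_e\Phi\in\theta(P_{\mathbf d})$. Moreover $\Phi=0$ only if all the $\mu_i$ are equal. Each of the $p$ weights therefore contributes dimension at least $p$.

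This proves the lower bound. Since $e_3=4$ and $e_4=6$, Theorem A gives the matching upper bounds for $j=3,4$. $\square$

## 5. Proof of Theorem C

### 5.1. Ideals with few generators and a large colon ideal

**Lemma 5.1.** *For all integers $t\ge0$ and $b\ge2$, there are a homogeneous ideal $J$ in a polynomial ring and a form $s\notin J$ of degree $2t$ with the following properties.*

- *$J$ is generated by $t+1$ blocks of $b$ forms, with zero forms allowed. The forms in each block have a common degree, which is at most $t+1$.*
- *$J:s$ contains at least $b^{(3/2)^t}$ independent linear forms.*

*Proof.* For $t=0$ take $J=(z_1,\dots,z_b)$ and $s=1$.

Let $t\ge1$, and put $m=\lceil\sqrt b\,\rceil$. Let $J'\subset T$ and $s'$ be given by induction for the parameters $t-1$ and $bm\ge b^{3/2}$. Split each block of generators of $J'$ into $b$ lists of length $m$. Write the resulting lists as $(f_{a,1},\dots,f_{a,m})$ for $1\le a\le tb$. With new variables $y_1,\dots,y_m$, put
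$$\mathfrak q=(y_iy_k:i<k)+(y_i^2-y_1^2:i>1),$$
$$J=\mathfrak q+\Big(\sum_iy_if_{a,i}:1\le a\le tb\Big),\qquad s=y_1^2s'.$$

The number of listed generators of $\mathfrak q$ is
$$\binom{m+1}2-1\le(m-1)^2+1\le b,$$
where the first inequality amounts to $(m-2)(m-3)\ge0$. So $J$ has the required block structure.

Modulo $\mathfrak q$ we have $y_k\sum_iy_if_{a,i}\equiv y_1^2f_{a,k}$. Hence $y_1^2J'\subseteq J$, and so $J':s'\subseteq J:s$. This supplies at least $(bm)^{(3/2)^{t-1}}\geq b^{(3/2)^t}$ independent linear forms.

Finally, $J\subseteq\mathfrak q+J'T[y]$, and $s$ is nonzero in
$$T[y]/(\mathfrak q+J'T[y])=(T/J')\otimes_K(K[y]/\mathfrak q).$$
Thus $s\notin J$. $\square$

### 5.2. From colon ideals to primes

**Lemma 5.2.** *Let $g_1,\dots,g_r$ be nonzero forms of degree $a$, and let $g_0$ be a nonzero form of degree $a+c$, where $c\ge0$. Put $\mathfrak c=(g_1,\dots,g_r):g_0$. Then $B(r,j)\ge\beta_{0,e}(\mathfrak c)$ whenever $j\ge e+c+1$.*

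*Proof.* Put $u=j-1-e\ge c$ and adjoin variables $\eta,\zeta$. Replace $g_0$ by $\zeta^{u-c}g_0$, and replace $g_i$ by $\eta^ug_i$ for $i\ge1$. This replaces $\mathfrak c$ by the extension of $\mathfrak c$ multiplied by $\eta^u$. So we may assume that all the $g_i$ have the same degree and that $e=j-1$.

Let $T$ be the ambient ring, and let
$$P=\ker\big(T[Y_0,\dots,Y_r]\to T[\tau],\quad Y_i\mapsto g_i\tau\big).$$
The image is a Rees algebra, which is a domain of dimension $\dim T+1$. So $P$ is a prime of height $r$. It is bihomogeneous for the $T$-degree and the $Y$-degree, hence homogeneous when all variables have degree one.

The part of $P$ of $Y$-degree zero vanishes, and its part of $Y$-degree one is the syzygy module of $g_0,\dots,g_r$. So the minimal generators of $P$ of bidegree $(e,1)$ are the minimal syzygies with coefficients of degree $e$. Taking the coefficient of $Y_0$ maps the syzygy module onto $\mathfrak c$. Hence $\beta_{0,e+1}(P)\ge\beta_{0,e}(\mathfrak c)$. $\square$

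### 5.3. Proof of part 1

Take $J$ and $s$ from Lemma 5.1. Let $f_1,\dots,f_r$ be the nonzero listed generators, so that $r\le b(t+1)$. Put $D=2t$, $d_i=\deg f_i\le D$ and $\nu=\dim(J:s)_1$. Adjoin variables $v,w,\omega$, and call the resulting ring $T$. Define forms of degree $2D$ by
$$g_0=w^Ds,\qquad g_1=\omega^{2D},\qquad g_{i+1}=v^Dw^{D-d_i}f_i\quad(1\le i\le r).$$
The form $g_1$ is needed only in part 2. Put $\mathfrak c=(g_2,\dots,g_{r+1}):g_0$.

Every element of $\mathfrak c$ is divisible by $v^D$. Also $v^D\notin\mathfrak c$, as one sees by setting $v=w=1$. On the other hand, if $\ell s=\sum a_if_i$, then $v^D\ell g_0=\sum w^{d_i}a_ig_{i+1}$. Therefore
$$\mathfrak c_e=0\ \text{ for }e\le D,\qquad\dim\mathfrak c_{D+1}\ge\nu.\tag{10}$$
By Lemma 5.2, $B(r,j)\ge\nu\geq b^{(3/2)^t}$ for all $j\ge D+2$. $\square$

### 5.4. Proof of part 2

Keep this notation, with $b=2$, and put $\rho=r+1\le2t+3$. In $T[x,y]$ define
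$$H=\sum_{i=0}^\rho g_ix^{\rho-i}y^i,\qquad\mathfrak d=(x^{\rho+1},y^{\rho+1}):H.$$
The ideal $\mathfrak d$ is bigraded by $T$-degree and $(x,y)$-degree. For $c=\sum_{i=0}^\rho c_ix^iy^{\rho-i}$ with $c_i\in T$, we have
$$cH\equiv\Big(\sum c_ig_i\Big)(xy)^\rho\pmod{(x^{\rho+1},y^{\rho+1})}.$$
Thus $\mathfrak d_{(e,\rho)}$ is the space of syzygies $(c_0,\dots,c_\rho)$ of $g_0,\dots,g_\rho$ with coefficients of degree $e$. If $e\le D+1$, then $e<2D$, and comparing powers of $\omega$ shows that every such syzygy has $c_1=0$. In particular $c_0\in\mathfrak c$.

Consider the surjection
$$\pi:\mathfrak d_{(D+1,\rho)}\to\mathfrak c_{D+1},\qquad c\mapsto c_0.$$
It kills $T_1\mathfrak d_{(D,\rho)}$, because $\mathfrak c_D=0$.

Next let $c'=\sum_{i<\rho}c'_ix^iy^{\rho-1-i}$ belong to $\mathfrak d_{(D+1,\rho-1)}$. Then $xc'$ corresponds to the syzygy $(0,c'_0,\dots,c'_{\rho-1})$. Its entry in position $1$ vanishes, so $c'_0=0$. Hence $\pi(xc')=\pi(yc')=0$.

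So $\pi$ factors through the space of minimal generators of $\mathfrak d$, and (10) gives $\beta_{0,D+1+\rho}(\mathfrak d)\ge\nu$. Apply Lemma 5.2 to $x^{\rho+1},y^{\rho+1}$ and $H$, where the difference of degrees is $2D-1$. We obtain $B(2,j)\ge\nu$ for $j\ge3D+\rho+1$, and $3D+\rho+1\le8t+4$. $\square$

### 5.5. The uniform estimate

Let $j\ge12$ and $t=\lfloor(j-4)/8\rfloor$. If $h\ge4(t+1)^2$, apply part 1 with $b=\lfloor h/(t+1)\rfloor\ge\sqrt h$. Otherwise apply part 2. In both cases
$$\log_hB(h,j)\ge\frac{(3/2)^t}{\log_2\big(4(t+1)^2\big)}.$$
Since $(3/2)^{1/8}>1.05$, the right side exceeds $1.05^{\,j}$ for all large $j$, independently of $h$. The upper bound follows from Theorem A. This completes the proof of Theorem C. $\square$

### 5.6. A consequence for Stillman's question

In [B+], three forms of degree $p^2$ are constructed whose quotient ring has projective dimension at least $p^{p-1}$. Lemma 5.1 improves this to doubly exponential growth in the degree.

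**Corollary 5.3.** *For every $t\ge1$ there is an ideal $I$ generated by three forms of degree at most $3t+2$ such that $\operatorname{pd}(S/I)\ge2^{(3/2)^t}$.*

*Proof.* Take $J=(f_1,\dots,f_r)$ and $s$ as above, with $b=2$. Put
$$I=\Big(x^r,\ y^r,\ \sum_{i=1}^rw^{t+1-d_i}f_ix^{r-i}y^{i-1}\Big),\qquad s^*=(xy)^{r-1}w^{t+1}s.$$
Multiplying the third generator by $w^{d_i}x^{i-1}y^{r-i}$ shows that $(xy)^{r-1}w^{t+1}f_i\in I$. Hence $J:s\subseteq I:s^*$. Also $s^*\notin I$, since $I\subseteq(x^r,y^r)+JS$.

So some associated prime of $I$ contains $J:s$, and therefore has height at least $2^{(3/2)^t}$. The projective dimension of $S/I$ is at least the height of each of its associated primes. $\square$
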